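\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Smooth quasilinear conductivities]{The Calder\'on problem for quasilinear conductivities without analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in dimension $n\ge3$ the Dirichlet--to--Neumann map of the equation $\nabla\cdot(\gamma(x,u,\nabla u)\nabla u)=0$ determines a smooth real conductivity $\gamma$ at every point $(x,u(x),\nabla u(x))$ reached by the measured solutions. Neither analyticity of $\gamma$ nor smallness of the data is assumed, and this set of points is optimal. Uniformly elliptic conductivities that become linear at large gradients are determined everywhere. The proof rests on local uniqueness, up to gauge, for non-self-adjoint anisotropic linear operators, which we obtain from a Carleman estimate in doubled variables.
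\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be a \emph{smooth domain}, that is, a bounded connected open set with $C^\infty$ boundary. All functions in this paper are real valued. To a conductivity $\gamma(x,s,p)$ we attach the flux $A(x,s,p)=\gamma(x,s,p)p$ and the Dirichlet problem
\begin{equation}\label{bvp}
\begin{cases}
\nabla\cdot(\gamma(x,u,\nabla u)\nabla u)=0&\text{in }\Omega,\\
u=f&\text{on }\p\Omega.
\end{cases}
\end{equation}
Write $Ju(x)=(x,u(x),\nabla u(x))$. A solution $u\in C^\infty(\ol\Omega)$ is \emph{elliptic} if $A_p(Ju(x))\xi\cdot\xi>0$ for all $x\in\ol\Omega$ and $\xi\ne0$. The applied voltages range over a connected open set $\U\subset C^\infty(\p\Omega)$ containing a constant function $s_0$. We assume that
\begin{enumerate}
\item[(H1)] $\gamma\in C^\infty(\ol\Omega\times\R\times\R^n)$,
\item[(H2)] there is a continuous map $\U\ni f\mapsto u_f\in C^\infty(\ol\Omega)$ such that $u_f$ is an elliptic solution of \eqref{bvp}.
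\end{enumerate}
The map in (H2) is unique. It exists on a small neighborhood of $s_0$ as soon as $\gamma(\cdot,s_0,0)>0$, see Appendix \ref{app_B}, and on all of $C^\infty(\p\Omega)$ under condition (G1) below. With $\nu$ the outer unit normal, the Dirichlet--to--Neumann map and the \emph{reachable set} are
\[
\Lambda_\gamma(f)=\nu\cdot A(Ju_f)|_{\p\Omega},\qquad
\mathcal R_\gamma=\{Ju_f(x):x\in\ol\Omega,\ f\in\U\}.
\]
The set $\mathcal R_\gamma$ is open in $\ol\Omega\times\R\times\R^n$ and contains $\ol\Omega\times\{s_0\}\times\{0\}$.

The quasilinear version of Calder\'on's problem \cite{Ca80} asks whether $\Lambda_\gamma$ determines $\gamma$. C\^arstea, Feizmohammadi, Kian, Krupchyk and Uhlmann \cite{CFKKU} proved that it determines the Taylor coefficients of $\gamma$ at $(s,p)=(s_0,0)$, and hence $\gamma$ itself under analyticity assumptions. These coefficients do not distinguish, for instance, $a(x)+b(x)e^{-1/|p|^2}$ from $a(x)$. Our first result removes analyticity and identifies exactly what the measurements determine.

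\begin{thm}\label{main}
Let $\Omega\subset\R^n$, $n\ge3$, be a smooth domain, and let $\U\subset C^\infty(\p\Omega)$ be a connected open set containing a constant. Let $\gamma_1,\gamma_2$ satisfy (H1) and (H2). Then
\begin{equation}\label{DN}
\Lambda_{\gamma_1}(f)=\Lambda_{\gamma_2}(f)\quad\text{for all }f\in\U
\end{equation}
if and only if $\gamma_1=\gamma_2$ on $\mathcal R_{\gamma_1}$. In that case the two families of solutions coincide, and $\mathcal R_{\gamma_1}=\mathcal R_{\gamma_2}$.
\end{thm}

In particular, data close to $s_0$ determine $\gamma$ on a full neighborhood of $\ol\Omega\times\{s_0\}\times\{0\}$.

We outline the proof. To see more than a Taylor series, we linearize at nonconstant solutions. The resulting operator
\begin{equation}\label{lin}
L_fv=\nabla\cdot\big(A_p(Ju_f)\nabla v+A_s(Ju_f)v\big)
\end{equation}
is anisotropic and in general not self-adjoint, so we need a uniqueness theorem for such operators.

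By an \emph{elliptic operator} we mean one of the form $\Delta_g+X+q$, with a metric $g$, a vector field $X$ and a function $q$ that are smooth up to the boundary. We call it \emph{invertible} on a domain if its Dirichlet problem there is uniquely solvable. Let $\BB$ be the unit ball, and let $\varepsilon=\varepsilon(n)>0$ be the constant fixed in Proposition \ref{carleman}. An invertible operator $P_0$ on $\Omega$ is \emph{nearly flat} if the following holds after an affine change of variables and the replacement of $P_0$ by $\kappa P_0\kappa$, with $\kappa>0$ smooth: $\Omega\subset\frac12\BB$, and $P_0$ extends to an invertible operator $\Delta_g+X+q$ on $\BB$ with $\|g-I\|_{C^4}+\|X\|_{C^4}<\varepsilon$. There are two basic examples.
\begin{enumerate}
\item[(a)] The operator $\nabla\cdot\gamma_0\nabla$, $0<\gamma_0\in C^\infty(\ol\Omega)$, is nearly flat on any smooth domain $\Omega$: dilate, extend $\gamma_0$, and take $\kappa$ proportional to $\gamma_0^{-1/2}$.
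\item[(b)] Any elliptic operator on $\ol\Omega$ is nearly flat on all smooth subdomains lying close enough to a given point of $\ol\Omega$: after an affine rescaling about that point it is close to $\Delta$.
\end{enumerate}

\begin{prop}\label{linear}
Let $P_0$ be nearly flat on a smooth domain $\Omega\subset\R^n$, $n\ge3$, and let $P_1,P_2$ be sufficiently close to $P_0$ in $C^\infty(\ol\Omega)$. For $v\in C^\infty(\ol\Omega)$ with $P_1v=0$, let $Tv$ solve $P_2Tv=0$, $Tv|_{\p\Omega}=v|_{\p\Omega}$. Assume that there are $e_\alpha\in C^\infty(\p\Omega)$ such that, for all such $v$,
\begin{equation}\label{cauchy}
\p_\nu(Tv-v)=\sum_{|\alpha|\le1}e_\alpha\p^\alpha v\quad\text{on }\p\Omega.
\end{equation}
Then there are $0<c\in C^\infty(\ol\Omega)$ and a diffeomorphism $\Phi$ of $\ol\Omega$, with $c=1$ and $\Phi=\Id$ on $\p\Omega$, such that $Tv=c\,(v\circ\Phi)$ for all such $v$. Moreover, $(c,\Phi)\to(1,\Id)$ in $C^\infty$ as $P_1,P_2\to P_0$.
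\end{prop}

Two further steps lead to Theorem \ref{main}. First, by varying $f$ we show that the gauges $(c,\Phi)$ come from a single transformation of the variables $(x,s)$, and isotropy of the flux forces it to be the identity. With example (a), this settles small data. Second, we enlarge the data until the graph of $Ju_f$ first meets the support of $\gamma_1-\gamma_2$. This can be arranged to happen at exactly one point. For nearby data the two linearizations then differ only in a small ball, where example (b) applies.

Our second result gives uniqueness everywhere. Consider the conditions
\begin{enumerate}
\item[(G1)] there is $C_0>0$ such that, on $\ol\Omega\times\R\times\R^n$,
\[
A_p\xi\cdot\xi\ge C_0^{-1}|\xi|^2,\quad |A_p|\le C_0,\quad |A_s|\le C_0,\quad |A_x|\le C_0(1+|p|),
\]
\item[(G2)] there is $\gamma_\infty\in C^\infty(\ol\Omega)$ such that $\gamma(x,s,p)\to\gamma_\infty(x)$ as $|p|\to\infty$, uniformly in $(x,s)$.
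\end{enumerate}
They hold for $a(x)+b(x)e^{-1/|p|^2}$ whenever $a>0$ and $b\ge0$ are smooth.

\begin{thm}\label{global}
Let $\Omega\subset\R^n$, $n\ge3$, be a smooth domain. Let $\gamma_1,\gamma_2$ satisfy (H1) and (G1), and let $\gamma_1$ satisfy (G2). If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$ on $C^\infty(\p\Omega)$, then
\[
\gamma_1=\gamma_2\quad\text{on }\ol\Omega\times\R\times\R^n.
\]
\end{thm}

\begin{rem}
For general smooth conductivities uniqueness everywhere is false, even with all data. If $\gamma_1=e^s$, then $u$ is a solution exactly when $e^u$ is harmonic. So (H2) holds with $\U=C^\infty(\p\Omega)$, and the gradient estimate for positive harmonic functions gives $|\nabla u_f(x)|\le n/\dist(x,\p\Omega)$. Adding to $\gamma_1$ a small function compactly supported in $\{|p|>n/\dist(x,\p\Omega)\}$ preserves ellipticity and does not change $\Lambda_{\gamma_1}$.

The hypothesis that $\U$ contains a constant cannot be omitted either. Let $\Omega$ be a spherical shell, $\gamma_1=1$ and $\gamma_2=\varphi'(s)$, where $\varphi\neq\Id$ is a diffeomorphism of $\R$ equal to the identity outside $[\frac13,\frac23]$. The solutions are related by $u_1=\varphi(u_2)$. Hence the measurements agree for data close to $0$ on one sphere and close to $1$ on the other, although $\gamma_1\ne\gamma_2$ at points reached by these solutions.
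\end{rem}

\begin{rem}
Theorem \ref{main} implies the uniqueness theorems of \cite{CFKKU} for conductivities that are real for real arguments and smooth in all variables. That paper also allows complex values and $C^{1,\alpha}$ dependence on $x$ in the nonlinear terms, which we do not. We also do not treat $n=2$ or partial data, and we do not know whether (G2) is needed in Theorem \ref{global}.
\end{rem}

We turn to earlier work. Sylvester and Uhlmann \cite{SU87} proved that for $n\ge3$ a positive linear conductivity in $C^\infty(\ol\Omega)$ is determined by its Dirichlet--to--Neumann map. This is the only inverse theorem that we use. Conductivities depending on $(x,u)$ were treated in \cite{Su96,SuU97}, and the idea of eliminating a data-dependent diffeomorphism by a further linearization goes back to \cite{SuU97}. Gradient dependence was studied in the plane in \cite{HS02}, and for conductivities independent of $x$ in \cite{MU20,Sh}, where \cite{Sh} includes some non-analytic classes. For conductivities depending on all of $(x,u,\nabla u)$, the results known to us \cite{CFKKU,KKU23,LW,WZ} proceed through Taylor coefficients at constant solutions. For semilinear equations, recovery on a reachable set appears in \cite{IS94}, and recovery of a general smooth nonlinearity near a solution in \cite{JNS}.

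For the linear anisotropic problem, Lin \cite{Lin} and Mu\~noz-Thon and Stefanov \cite{MS} proved local rigidity of Euclidean and of conformally Euclidean metrics, respectively. There one of the two metrics is the background itself. The preprints \cite{OA1,OA2} establish global uniqueness from a boundary patch for smooth metrics, and for metrics together with a unitary connection. These theorems concern self-adjoint operators and do not cover \eqref{lin}.

The scheme of Section \ref{sec_linear} is close to those works. Choosing the gauge through an embedding by solutions is done in \cite{MS}, see also \cite{LLS20}. Bounding the functional $v\mapsto Tv(y)$ at scale $r$, and then improving a discrepancy of size $r$ to $r^{3/2}$ by Taylor expansion and interpolation, is the strategy of \cite{OA1}. In \cite{OA1} that bound comes from continuing a mixed Green kernel and from an estimate on shrinking spheres. We obtain it from a single weighted inequality, modelled on the $L^2$ methods of H\"ormander \cite{Ho65} and Berndtsson \cite{Be09}, which needs neither self-adjointness nor boundary determination.

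Section \ref{sec_main} deduces Theorem \ref{main} from Proposition \ref{linear}. Section \ref{sec_carleman} contains the Carleman estimate, Section \ref{sec_linear} the proof of Proposition \ref{linear}, and Section \ref{sec_global} the proof of Theorem \ref{global}. The appendices collect standard facts about jets of solutions and about \eqref{bvp}. Linear elliptic theory \cite{GT} and unique continuation from open sets and from Cauchy data \cite{Ar57} are used freely.

\section{Proof of Theorem \ref{main}. Reduction to a linear problem}\label{sec_main}

\subsection{Linearization}

The following lemma is proved in Appendix \ref{app_A}.

\begin{lem}\label{jets}
Let $P$ be an invertible elliptic operator on a smooth domain $\Omega$, and consider the solutions $v\in C^\infty(\ol\Omega)$ of $Pv=0$.
\begin{enumerate}
\item[(i)] Their $2$-jets at any $y\in\ol\Omega$ fill the hyperplane defined by $Pv(y)=0$.
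\item[(ii)] Their $1$-jets at two distinct points of $\ol\Omega$ can be prescribed arbitrarily.
\end{enumerate}
\end{lem}

Call a finite family of solutions \emph{spanning} if its $2$-jets span the hyperplane in (i) at every point of $\ol\Omega$. Its $1$-jets then span $\R^{n+1}$. Spanning families exist by compactness, and the property is stable under small perturbations of the operator and the solutions.

By Appendix \ref{app_B}, the operator $L_f$ in \eqref{lin} and its transpose $L_f^t$ are invertible on every smooth subdomain. Also, $u_{f+\sum t_kh_k}(x)$ is smooth in $(t_1,\dots,t_m,x)$, and its $t_k$-derivative at $t=0$ solves $L_fv=0$, $v|_{\p\Omega}=h_k$. If these derivatives form a spanning family, then $(t,x)\mapsto Ju_{f+\sum t_kh_k}(x)$ is a submersion near $t=0$. Hence $\mathcal R_\gamma$ is open.

If $\gamma_1=\gamma_2$ on the open set $\mathcal R_{\gamma_1}$, then $f\mapsto u_{1,f}$ is also a map as in (H2) for $\gamma_2$. By uniqueness $u_{1,f}=u_{2,f}$, and \eqref{DN} follows. From now on we assume \eqref{DN}.

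We write $A_j$ and $L_{j,f}$ for the objects attached to $\gamma_j$. On a smooth domain $\omega\subset\Omega$, the linear Dirichlet--to--Neumann map of $L_{j,f}$ sends the boundary value of a solution $v$ to $\nu\cdot(A_{j,p}\nabla v+A_{j,s}v)|_{\p\omega}$. Differentiating \eqref{DN} shows that these maps agree for $j=1,2$ when $\omega=\Omega$. Since $\nu\cdot A_{2,p}\nu>0$, their agreement on $\omega$ implies a relation of the form \eqref{cauchy} on $\p\omega$.

\subsection{Removing the gauge}

\begin{lem}\label{gauge}
Let $f^*\in\U$. Assume that $u_{1,f^*}=u_{2,f^*}=:u^*$, and that $A_1-A_2$ vanishes on $Ju^*(\ol\Omega)$ together with its first derivatives in $(s,p)$. Let $\omega\subset\Omega$ be a smooth domain on which $L_{1,f^*}=L_{2,f^*}$ is nearly flat. Suppose that for all $f$ near $f^*$,
\begin{enumerate}
\item[(i)] $u_{1,f}=u_{2,f}$ and $\nu\cdot A_1(Ju_{1,f})=\nu\cdot A_2(Ju_{2,f})$ on $\p\omega$,
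\item[(ii)] $L_{1,f}$ and $L_{2,f}$ have the same Dirichlet--to--Neumann map on $\omega$.
\end{enumerate}
Then $\gamma_1=\gamma_2$ on a neighborhood of $Ju^*(\ol\omega)$ in $\ol\omega\times\R\times\R^n$.
\end{lem}

\begin{proof}
Let $h_1,\dots,h_m$ be the boundary values of a spanning family for $L_{1,f^*}$ on $\Omega$. For small $t\in\R^m$, let $u_j(t,\cdot)$ and $L_j$ be the solution and the linearization with data $f^*+\sum t_kh_k$. The functions $\p_{t_k}u_j$ form a spanning family for $L_j$. By (i), (ii) and Proposition \ref{linear},
\begin{equation}\label{contact}
(d_tu_2)(t,y)=c(t,y)\,(d_tu_1)(t,\Phi(t,y)),\qquad y\in\ol\omega.
\end{equation}
Here $(c,\Phi)$ is close to $(1,y)$, with equality if $t=0$ or $y\in\p\omega$. Since $(c,x)\mapsto c\,d_tu_1(t,x)$ is an immersion, the implicit function theorem shows that $c$ and $\Phi$ are smooth in $(t,y)$.

\smallskip\noindent
\emph{Step 1. The gauge is a transformation of $(y,s)$.} Fix $y$, and consider the $1$-forms in the variable $t$
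\[
\theta=d_tu_2,\quad\theta_a=d_t\p_au_2,\quad
\theta'=(d_tu_1)(t,\Phi),\quad\theta'_a=(d_t\p_au_1)(t,\Phi).
\]
By \eqref{contact} and its $y$-derivatives, $(\theta,\theta_a)$ and $(\theta',\theta_a')$ are bases of the same $(n+1)$-dimensional space $\mathcal I$. Exterior differentiation of \eqref{contact} in $t$ gives
\[
d_tc\wedge\theta'+c\sum_ad_t\Phi^a\wedge\theta_a'=0.
\]
By Cartan's lemma, $d_t\Phi^a\in\mathcal I$, say $d_t\Phi^a=\xi^a\theta+\sum_bS^{ab}\theta_b$ with smooth coefficients. It follows that the $t$-differentials of all components of $Ju_1(t,\Phi(t,y))$ belong to $\mathcal I$.

We claim that $S=0$. By \eqref{contact} and the spanning property, the operators $w\mapsto L_2(c\,w\circ\Phi)$ and $w\mapsto(L_1w)\circ\Phi$ are proportional at each point. If $a_j$ is the symmetric part of $A_{j,p}(Ju_j)$ and $D\Phi=\p_y\Phi$, then
\begin{equation}\label{conformal}
D\Phi\,a_2\,D\Phi^T=\mu\,(a_1\circ\Phi)
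\end{equation}
with a positive scalar $\mu$. Let $H$ be symmetric with $\tr(a_2H)=0$. By the spanning property there is a direction in $t$, annihilated by $\mathcal I$, in which the derivative of $D^2u_2(t,y)$ is $H$. In this direction $a_2$ and $a_1\circ\Phi$ are stationary, while $D\Phi$ has derivative $SH$. Differentiate \eqref{conformal} and put $S'=a_2^{-1/2}D\Phi^{-1}Sa_2^{-1/2}$, $H'=a_2^{1/2}Ha_2^{1/2}$. We find that
\[
S'H'+H'S'^T\in\R I\quad\text{for every symmetric trace-free }H'.
\]
Take orthonormal $e_1,e_2,e_3$ and $H'=e_1\otimes e_2+e_2\otimes e_1$. The $(3,3)$ entry shows that the left side vanishes, and applying it to $e_3$ gives $S'^Te_3\perp e_1,e_2$. Thus every nonzero vector is an eigenvector of $S'^T$. So $S'$ is scalar, and then $S'=0$.

Consequently $d_t\Phi$ and $d_t(u_1\circ\Phi)$ are multiples of $d_tu_2\ne0$. By the rank theorem and compactness of $\ol\omega$, there is a smooth map $\Theta=(X,U)$, defined near the graph of $u^*$ over $\ol\omega$, such that for small $t$
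\begin{equation}\label{Theta}
\Theta(y,u_2(t,y))=\big(\Phi(t,y),u_1(t,\Phi(t,y))\big).
\end{equation}
The map $\Theta$ fixes the graph of $u^*$ pointwise. On that graph \eqref{contact} gives $U_s-\nabla u^*\cdot X_s=1$, so $D\Theta$ is invertible there. Put
\begin{align*}
\NN&=\{(y,s):y\in\ol\omega,\ |s-u^*(y)|<\eta\},\\
\NN^1&=\{(y,s,p):(y,s)\in\NN,\ |p-\nabla u^*(y)|<\eta\}.
\end{align*}
Choose $\eta$ so small that $D\Theta$ is invertible on $\NN$ and every point of $\NN^1$ equals $Ju_2(t,y)$ for some $t$ as in \eqref{Theta}. By (i), $\Theta$ fixes the points of $\NN$ with $y\in\p\omega$.

\smallskip\noindent
\emph{Step 2. Comparison of the fluxes.} Pull $A_1$ back by $\Theta$:
\[
\tilde A(y,s,p)=\adj(M)A_1(\Theta(y,s),p'),
\]
where $M=X_y+X_s\otimes p$ and $p'=M^{-T}(U_y+U_sp)$. Along $u_2$ we have $M=D\Phi$ and $p'=(\nabla u_1)\circ\Phi$. The Piola identity therefore gives $\nabla\cdot\tilde A(Ju_2)=0$. Since $\Phi$ fixes $\p\omega$ pointwise, $\adj(D\Phi)^T\nu=\nu$ there, and (i) gives
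\[
\nu\cdot\tilde A(Ju_2)=\nu\cdot A_2(Ju_2)\quad\text{on }\p\omega.
\]

Differentiate these two identities in $t$. The first shows that the linearization $\tilde L$ of $\nabla\cdot\tilde A$ at $u_2$ annihilates a spanning family for $L_2$. Hence $\tilde L=\beta L_2$ for a smooth function $\beta$. The second gives $\nu\cdot\tilde A_p\nu=\nu\cdot A_{2,p}\nu$, so $\beta=1$ on $\p\omega$. Both operators have divergence form, so $L_2^t\beta=\tilde L^t1=0=L_2^t1$. Thus $\beta=1$ and $\tilde L=L_2$.

In particular $\p_p(\tilde A-A_2)$ is antisymmetric on $\NN^1$. This is the Euclidean Killing equation in $p$, and hence
\begin{equation}\label{null}
\tilde A(y,s,p)=\gamma_2(y,s,p)p+b(y,s)+B(y,s)p,\qquad B^T=-B.
\end{equation}

\smallskip\noindent
\emph{Step 3. Isotropy gives $B=0$.} Fix $(y,s)\in\NN$. Let $e=(0,1)\in\R^{n+1}$, $\mathsf n=(-p,1)$, and write
\[
e'=D\Theta^{-1}e=(\zeta,\kappa),\qquad
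G=D\Theta^{-1}D\Theta^{-T}=\begin{pmatrix}G_0&g\\g^T&*\end{pmatrix}.
\]
The flux $A_1$ is a positive multiple of the horizontal part of
\[
(p',|p'|^2)=|\mathsf n'|^2e-(\mathsf n'\cdot e)\mathsf n',\qquad\mathsf n'=(-p',1).
\]
The map $D\Theta$ sends $(w,p\cdot w)$ to $(Mw,p'\cdot Mw)$, so $\mathsf n'$ is proportional to $D\Theta^{-T}\mathsf n$. Hence $\tilde A$ is a nonzero multiple of the horizontal part of $(\mathsf n\cdot G\mathsf n)e'-(\mathsf n\cdot e')G\mathsf n$, which is
\[
W(p)=(\mathsf n\cdot G\mathsf n)\zeta+(\kappa-\zeta\cdot p)(G_0p-g).
\]
The quadratic part $W_2(p)=(p\cdot G_0p)\zeta-(\zeta\cdot p)G_0p$ of $W$ is orthogonal to $p$. By \eqref{null},
\begin{equation}\label{wedge}
(b+Bp)\wedge p\wedge W(p)=0
\end{equation}
on a ball, hence for all $p$. Suppose that $B\ne0$.

The terms of degree four in \eqref{wedge} give $Bp\wedge W_2(p)=0$, because both vectors are orthogonal to $p$. Assume $\zeta\ne0$. Taking $p\perp\zeta$ gives $B(\zeta^\perp)\subset\R\zeta$, so the range of $B$ lies in the span of $\zeta$ and $B\zeta$. For generic $p$ the same is then true of $W_2(p)$, and so of $G_0p$. This is impossible, since $G_0$ is invertible and $n\ge3$. Thus $\zeta=0$ and $\kappa\ne0$.

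The cubic terms now give $Bp\wedge p\wedge G_0p=0$. Contracting with $p$, we get
\[
(p\cdot G_0p)\,Bp\wedge p=|p|^2\,Bp\wedge G_0p .
\]
The polynomial $|p|^2$ is irreducible. If it divided every entry $(Bp)_ip_j-(Bp)_jp_i$, evaluation at a third coordinate vector would give $Bp\wedge p\equiv0$, and so $B=0$. Hence it divides $p\cdot G_0p$, that is, $G_0$ is scalar.

If $g=0$, then $\tilde A$ is parallel to $p$, and \eqref{null} gives $B=0$. If $g\ne0$, then \eqref{wedge} gives $Bp\wedge p\wedge g=0$, whence $B(g^\perp)\subset\R g$. Choose $w\ne0$ orthogonal to $g$ and $Bg$. Then $Bw=0$ by antisymmetry, and the choice $p=g+w$ gives $Bg=0$. Antisymmetry now gives $B=0$ on $g^\perp$ as well. In both cases we have a contradiction, so $B=0$.

\smallskip\noindent
\emph{Step 4. Conclusion.} The identity $\tilde L=L_2$ now says that $\nabla\cdot(b_sv)=0$ for all $v$, so $b_s=0$ on $\NN$. On $Ju^*(\ol\omega)$ we have $\tilde A=A_1=A_2$. Therefore $b=0$, and $\tilde A=A_2$ on $\NN^1$.

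It follows that $W(p)\wedge p\equiv0$. This forces $W_2=0$, so $\zeta=0$, and then $g=0$. Thus $e$ is an eigenvector of both $D\Theta$ and $D\Theta^T$, which means that $X_s=0$ and $U_y=0$. In particular $X(y,s)=X(y,u^*(y))=y$.

Fix $(y,s)\in\NN$. The function $U(\cdot,s)$ is constant on the component of $\{y'\in\ol\omega:|u^*(y')-s|<\eta\}$ containing $y$. This component meets $\p\omega$ or $\{u^*=s\}$. Otherwise $u^*-s$ would have one sign on it, with modulus less than $\eta$ inside and equal to $\eta$ on its boundary, contrary to the maximum principle. Hence $U(y,s)=s$. So $\Theta=\Id$, and $A_1=\tilde A=A_2$ on $\NN^1$.
\end{proof}

\subsection{Continuation in the boundary data}

Let $\Sigma$ be the support of $\gamma_1-\gamma_2$ in $\ol\Omega\times\R\times\R^n$, and set
\[
\OO=\{f\in\U:u_{1,f}=u_{2,f},\ Ju_{1,f}(\ol\Omega)\cap\Sigma=\emptyset\}.
\]
This set is open, by the local uniqueness in Appendix \ref{app_B}. It suffices to show that $\OO=\U$.

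At the constant $s_0$ we have $A_j=0$, $A_{j,s}=0$ and $A_{j,p}=\gamma_j(\cdot,s_0,0)I$. By \cite[Theorem 0.1]{SU87}, $\gamma_1(\cdot,s_0,0)=\gamma_2(\cdot,s_0,0)$. Lemma \ref{gauge} with $\omega=\Omega$, together with example (a), gives $s_0\in\OO$. Suppose that $\OO\ne\U$. By connectedness there is $f_0\in\U\cap\p\OO$.

\smallskip\noindent
\emph{A single point of contact.} Take $f_1\in\OO$ so close to $f_0$ that, with $h_1=f_0-f_1$, the segment $\{f_1+t_1h_1:|t_1|\le1\}$ lies in $\U$. Choose $h_2,h_3,\dots$ with dense span in $C^\infty(\p\Omega)$, and so small that
\[
f(t)=f_1+\sum_{k\ge1}t_kh_k
\]
converges in $C^\infty$, uniformly on the closed unit ball of $\ell^2$, to an element of $\U$. Then $f(t)$ is continuous on this ball for the weak topology. The subset where $f(t)\notin\OO$ is therefore weakly compact. It contains $(1,0,\dots)$ and does not contain $0$. Let $t^*\ne0$ be an element of it of least norm, and put $f^*=f(t^*)$.

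We have $f(at^*)\in\OO$ for $0\le a<1$. By continuity, $u_{1,f^*}=u_{2,f^*}=:u^*$, and $\gamma_1-\gamma_2$ vanishes to infinite order on $Ju^*(\ol\Omega)$. Since $f^*\notin\OO$, there is $x_0\in\ol\Omega$ with $Ju^*(x_0)\in\Sigma$.

We claim that $x_0$ is unique. For finitely supported $t$, let $v_t$ solve $L_{1,f^*}v_t=0$ with boundary value $\sum t_kh_k$. By Lemma \ref{jets} and density, the map $t\mapsto(v_t(x_0),\nabla v_t(x_0))$ is onto. Let $t$ be in its kernel. The implicit function theorem gives a curve through $t^*$ with tangent $t$, lying in a finite-dimensional affine space, along which $Ju_1(x_0)$ is constant. The corresponding data are not in $\OO$, so minimality gives $\langle t^*,t\rangle=0$. Hence
\[
\langle t^*,t\rangle=\ell_{x_0}(v_t(x_0),\nabla v_t(x_0))
\]
for all finitely supported $t$, with a nonzero linear form $\ell_{x_0}$. A second point of contact would give, by density, a nontrivial linear relation between the $1$-jets at two points of all solutions. This contradicts Lemma \ref{jets}(ii).

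\smallskip\noindent
\emph{Localization.} By example (b), we may choose a smooth domain $\omega\subset\Omega$ on which $L_{1,f^*}$ is nearly flat and which contains $\Omega\cap\{|x-x_0|<2\eta\}$ for some $\eta>0$. Put $K=\ol\Omega\cap\{|x-x_0|\le\eta\}$, and decrease $\eta$ so that $\Omega\setminus K$ is connected and $\p\Omega\not\subset K$. We check (i) and (ii) of Lemma \ref{gauge}.

For $f$ near $f^*$ and $x\in\ol\Omega\setminus K$, the segment joining $Ju_{1,f}(x)$ to $Ju_{2,f}(x)$ avoids $\Sigma$, and $A_1$ is elliptic on it. Thus $u_{1,f}-u_{2,f}$ solves a linear elliptic equation in $\Omega\setminus K$. By \eqref{DN} its Cauchy data vanish on $\p\Omega\setminus K$, so it vanishes in $\Omega\setminus K$. Together with \eqref{DN} on $\p\omega\cap\p\Omega$, this gives (i).

For (ii), consider the forms
\[
\mathcal E_j(v,w)=\int\big(A_{j,p}(Ju_{j,f})\nabla v+A_{j,s}(Ju_{j,f})v\big)\cdot\nabla w\,dx.
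\]
The coefficients of $\mathcal E_1-\mathcal E_2$ are supported in $K$. By Green's formula, the linear Dirichlet--to--Neumann maps agree on $\Omega$, or on $\omega$, if and only if
\begin{equation}\label{aless}
(\mathcal E_1-\mathcal E_2)(v,w)=0
\end{equation}
for all $H^1$ solutions of $L_{1,f}v=0$ and $L_{2,f}^tw=0$ on that domain. We pass from $\Omega$ to $\omega$ by a Runge argument, as in \cite{AU04}.

Fix a solution $w$ on $\Omega$ and let $\ell=(\mathcal E_1-\mathcal E_2)(\cdot,w)$. Let $\phi\in H^1_0(\Omega)$ satisfy $\mathcal E_1(v,\phi)=\ell(v)$ for $v\in H_0^1(\Omega)$. Both sides vanish when $L_{1,f}v=0$ in $\Omega$, so this identity holds for all $v\in H^1(\Omega)$. Thus $L_{1,f}^t\phi=0$ in $\Omega\setminus K$, with zero Cauchy data on $\p\Omega\setminus K$. It follows that $\phi=0$ outside $K$, and $\phi\in H_0^1(\omega)$. If $v$ is a solution on $\omega$, we cut it off away from $K$ and obtain $\ell(v)=\mathcal E_1(v,\phi)=0$.

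So \eqref{aless} holds for solutions $v$ on $\omega$ and $w$ on $\Omega$. Fixing $v$ and repeating the argument with $L_{2,f}^t$ in place of $L_{1,f}$, we get \eqref{aless} on $\omega$. This is (ii).

Lemma \ref{gauge} now gives $\gamma_1=\gamma_2$ near $Ju^*(x_0)$, although this point lies in $\Sigma$. Hence $\OO=\U$, and Theorem \ref{main} follows from Proposition \ref{linear}.

\section{A Carleman estimate for functionals on solutions}\label{sec_carleman}

Let $\Omega\subset\frac12\BB$ be a smooth domain. Let $P_j=\Delta_{g_j}+X_j+q_j$, where $P_1$ acts in $x\in\ol\BB$ and $P_2$ acts in $y\in\ol\Omega$. For a large number $\tau$, put $\sigma=\tau^{-2}$ and $\varepsilon=\tau^{-3}$. We assume that, for some $M\ge1$ and $0<r\le\varepsilon/M$,
\begin{equation}\label{hyp}
\|g_j-I\|_{C^4}+\|X_j\|_{C^4}\le\varepsilon,\quad
\|q_j\|_{C^1}\le M,\quad
\|g_1-g_2\|_{C^1(\ol\Omega)}\le\varepsilon r.
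\end{equation}
Set
\[
z=x-y,\quad\lambda=r^{-2},\quad\rho=(\tau r^2+|z|^2)^{1/2},\quad\chi=1+\sigma|y|^2,
\]
and define the weight
\begin{equation}\label{weight}
\psi(x,y)=\lambda\rho^2\chi-\tau=\lambda\chi|z|^2+\tau\sigma|y|^2.
\end{equation}
Let $dV_j$ be the volume element of $g_j$, and let $\HH=\{v\in L^2(\BB):P_1v=0\}$. For each $y$ we give $\HH$ the norm
\[
\|v\|_y^2=\int_\BB v^2e^{-\psi(x,y)}dV_1(x),
\]
and we use the same symbol for the dual norm on $\HH^*$.

\begin{prop}\label{carleman}
Let $n\ge3$. There are $\tau$ and $C$, depending only on $n$, such that under \eqref{hyp}
\begin{equation}\label{est}
\int_\Omega\|W(y)\|_y^2\,dy\le Cr^2\int_\Omega\|P_2W(y)\|_y^2\,dy
\end{equation}
for all $W\in C^\infty(\ol\Omega;\HH^*)$ with $W=\p_\nu W=0$ on $\p\Omega$.
\end{prop}

In this section all implicit constants depend only on $n$.

\subsection{Reduction to an inequality on the product}

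By density in $H^2_0(\Omega;\HH^*)$ we may assume that $W$ has compact support. Give $\BB\times\Omega$ the metric $g_1\oplus g_2$ and the measure $d\mu=e^\psi dV_1dV_2$. Unless stated otherwise, norms, inner products and formal adjoints refer to $\mu$.

Let $L_1$ be the transpose of $P_1$ with respect to $dV_1$, and let $L_2=P_2$. Changing the meaning of $X_1$ and $q_1$, we write
\[
L_j=L_j^0+q_j,\qquad L_j^0=\Delta_j+X_j.
\]
Here $\Delta_j$ and $\nabla_j$ denote the Laplacian and gradient of the $j$th factor. The bounds \eqref{hyp} persist up to constants.

Let $w(\cdot,y)\in\HH$ represent $W(y)$ in the inner product of $\|\cdot\|_y$, and put $F=e^{-\psi}w$. Then $F\in C_0^\infty(\Omega;L^2(\BB))$, $F$ is smooth in $\BB\times\Omega$, and
\[
W(y)v=\int_\BB Fv\,dV_1,\qquad L_1^*F=0,\qquad
\|F\|^2=\int_\Omega\|W(y)\|_y^2\,dV_2.
\]
If $F'$ is orthogonal to $L_1C_0^\infty(\BB\times\Omega)$, then $w'(\cdot,y)=e^\psi F'(\cdot,y)$ belongs to $\HH$ for almost every $y$. In that case
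\[
\langle L_2F,F'\rangle=\int_\Omega(P_2W)(y)\,w'(\cdot,y)\,dV_2,\qquad
\|F'\|^2=\int_\Omega\|w'(\cdot,y)\|_y^2\,dV_2.
\]
So the squared distance from $L_2F$ to $L_1C_0^\infty$ is at most $\int\|P_2W\|_y^2dV_2$. It therefore suffices to prove
\begin{equation}\label{goal}
\|F\|\le Cr\|L_1G-L_2F\|,\qquad G\in C_0^\infty(\BB\times\Omega).
\end{equation}

\subsection{The commutator identity}

Put $a_1=G$, $a_2=-F$, and
\[
\mathcal B_{jk}(a,b)=\langle L_ja,L_kb\rangle-\langle L_k^*a,L_j^*b\rangle,\qquad
\mathcal L=\sum_{j,k=1}^2\mathcal B_{jk}(a_j,a_k).
\]
Since $L_1^*F=0$,
\begin{equation}\label{hodge}
\|L_1G-L_2F\|^2=\|L_1^*G\|^2+\|L_2^*F\|^2+\mathcal L\ge\mathcal L.
\end{equation}
No boundary terms arise below. Indeed, $\mathcal B_{22}(F,F)$ involves only derivatives in $y$, and every other term contains $G$.

Fix $j,k$ and let $a=a_j$, $b=a_k$. The index $\alpha$ runs over the $j$th factor and $i$ over the $k$th. Indices on functions denote covariant derivatives, and $L_j^0$ acts covariantly on tensors. We have
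\[
L_k^*=L_k+2Y+m,\qquad Y=\nabla_k\psi-X_k,\quad m=\dv Y+Y\psi.
\]
As $L_j$ and $L_k$ commute, $\mathcal B_{jk}(a,b)=\langle[2Y+m,L_j]a,b\rangle$. A direct computation gives
\begin{align*}
[2Y+m,L_j]a={}&-4(\nabla^\alpha Y^i)a_{\alpha i}-2(L_j^0Y^i)a_i\\
&+2\big(Y^i\nabla_iX_j^\alpha-m^\alpha-\Ric(Y)^\alpha\big)a_\alpha
+(2Yq_j-L_j^0m)a.
\end{align*}
In the first two terms we integrate the $i$-derivative by parts. Using $\nabla_i\nabla^\alpha Y^i=\nabla^\alpha\dv Y+\Ric(Y)^\alpha$ and the definition of $m$, we get
\[
\mathcal B_{jk}(a,b)=\int\Big(4(\nabla^\alpha Y^i)a_\alpha b_i+I^\alpha a_\alpha b+2(L_j^0Y^i)ab_i+I^0ab\Big)d\mu,
\]
where
\begin{align*}
I^\alpha&=2\nabla^\alpha\dv Y+2\Ric(Y)^\alpha+2\big[\psi_i\nabla^\alpha Y^i-Y^i\psi_i^{\ \alpha}\big]+2Y^i\nabla_iX_j^\alpha,\\
I^0&=2\dv L_j^0Y-L_j^0\dv Y+\big[\psi_iL_j^0Y^i-Y^iL_j^0\psi_i\big]-2\psi_{\alpha i}\nabla^\alpha Y^i+2Yq_j.
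\end{align*}
In both square brackets the terms quadratic in $\psi$ cancel. We have $\rho\le2$, $\lambda\rho\ge1/r$, and
\[
|\nabla\psi|\lesssim\lambda\rho,\qquad|\nabla^2\psi|\lesssim\lambda,\qquad|\nabla^3\psi|+|\nabla^4\psi|\lesssim\sigma\lambda.
\]
Put $\varphi_j=L_j^0\psi$ and $s_{jk}=\psi_{\alpha i}\psi^{\alpha i}$. Then
\begin{align*}
\nabla^\alpha Y^i&=\psi^{\alpha i}+O(\varepsilon),&
I^\alpha&=2\nabla^\alpha\varphi_k+O(\varepsilon\lambda\rho),\\
L_j^0Y^i&=\nabla^i\varphi_j+O(\varepsilon\lambda\rho),&
I^0&=-2s_{jk}+O(\sigma\lambda+M\lambda\rho).
\end{align*}
Let $V=(V_1,V_2)=(\nabla_1G,-\nabla_2F)$. Summing over $j$ and $k$, we obtain
\begin{equation}\label{levi}
\begin{aligned}
\mathcal L=\int\Big(&4\nabla^2\psi(V,V)+4(G\,d\varphi_1-F\,d\varphi_2)(V)\\
&-2(s_{11}G^2-2s_{12}FG+s_{22}F^2)+R\Big)d\mu,
\end{aligned}
\end{equation}
where
\begin{equation}\label{R}
|R|\lesssim\varepsilon|V|^2+\varepsilon\lambda\rho|V|(|F|+|G|)+(\sigma\lambda+M\lambda\rho)(F^2+G^2).
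\end{equation}

\subsection{The principal terms}

Regard $V_1,V_2$ as vectors in Euclidean $\R^n$, and put $H=G-F$. Define
\begin{align*}
E_1&=\int\lambda|V_1-V_2|^2d\mu,&E_0&=\int\lambda^2H^2d\mu,\\
K_1&=\int\sigma\lambda\rho^2|V_2|^2d\mu,&K_0&=\int\sigma\lambda^2\rho^2F^2d\mu.
\end{align*}
Let $Q$ be the sum of the four integrands, and let $\mathcal Q=\int Q\,d\mu$. We have $\lambda\rho^2\ge\tau$ and
\begin{equation}\label{sizes}
\sqrt\lambda\,|V_1-V_2|+\lambda|H|+\sqrt{\sigma\lambda}\,\rho|V|+\sqrt\sigma\,\lambda\rho(|F|+|G|)\lesssim\sqrt Q.
\end{equation}
Call a term \emph{negligible} if it is $O(\tau^{-1/2}Q)$. By \eqref{R} and \eqref{sizes}, $R=O((\varepsilon/\sigma+1/\tau+Mr/\sigma)Q)$ is negligible. We examine the other three terms of \eqref{levi}.

Let $h_1=g_1^{-1}(x)$ and $h_2=g_2^{-1}(y)$, and let $\Gamma_1,\Gamma_2$ be the Christoffel symbols at $x$ and $y$, respectively. By \eqref{hyp},
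\begin{equation}\label{close}
|h_1-h_2|+|\p h_1-\p h_2|+|\Gamma_1-\Gamma_2|\lesssim\varepsilon\rho.
\end{equation}
Also, $\p_x\psi=2\lambda\chi z$ and $\p_y\psi=-2\lambda\chi z+2\sigma\lambda\rho^2y$. The $(j,k)$ block of $\nabla^2\psi$ is therefore $(-1)^{j+k}2\lambda\chi(I+M_{jk})$, where
\begin{equation}\label{blocks}
\begin{gathered}
M_{11}=-\Gamma_1\cdot z,\qquad M_{12}=M_{21}^T=-2\sigma\chi^{-1}z\otimes y,\\
M_{22}=\Gamma_2\cdot z+M_{12}+M_{21}+\sigma\chi^{-1}\rho^2I+O(\varepsilon\rho^2).
\end{gathered}
\end{equation}
Here $\Gamma\cdot z$ is the matrix with entries $\sum_c\Gamma_{ab}^cz_c$. In particular, $M_{jk}=O(\sigma\rho)$, and by \eqref{close}
\begin{equation}\label{alt}
M_{11}-M_{12}-M_{21}+M_{22}=\sigma\chi^{-1}\rho^2I+O(\varepsilon\rho^2).
\end{equation}

\smallskip\noindent
\emph{The first term.} Writing $V_1=V_2+(V_1-V_2)$ and using \eqref{alt}, we get
\begin{align*}
\nabla^2\psi(V,V)={}&2\lambda|V_1-V_2|^2+2\sigma\lambda\rho^2|V_2|^2\\
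&+O\big(\sigma\lambda|V_1-V_2|^2+\sigma\lambda\rho|V_1-V_2||V|+\varepsilon\lambda\rho^2|V|^2\big).
\end{align*}
The error is $O((\sqrt\sigma+\varepsilon/\sigma)Q)$, which is negligible.

\smallskip\noindent
\emph{The second term.} We have
\[
\varphi_1=2\lambda\chi\tr h_1+\lambda\,\beta_1\cdot z,\qquad
\varphi_2=2\lambda\chi\tr h_2+\lambda\,\beta_2\cdot z+\lambda\beta_3\rho^2,
\]
with coefficients $\beta_l(x,y)$ that are $O(\sigma)$ in $C^1$. Thus $d\varphi_j=O(\sigma\lambda)$. The operator $\p_x+\p_y$ annihilates $z$ and $\rho$, so \eqref{close} gives $(\p_x+\p_y)(\varphi_1-\varphi_2)=O(\sigma\lambda\rho)$. Hence
\begin{align*}
|(G\,d\varphi_1-F\,d\varphi_2)(V)|&=|H\,d\varphi_1(V)+F\,d(\varphi_1-\varphi_2)(V)|\\
&\lesssim\sigma\lambda\big(|H||V|+|F||V_1-V_2|+\rho|F||V|\big).
\end{align*}
By \eqref{sizes} this is $O(Q/(\sqrt\lambda\rho))$, which is negligible.

\smallskip\noindent
\emph{The third term.} We write
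\[
s_{11}G^2-2s_{12}FG+s_{22}F^2=s_{11}H^2+2(s_{11}-s_{12})FH+(s_{11}-2s_{12}+s_{22})F^2.
\]
By \eqref{close} and \eqref{blocks},
\[
s_{jk}=4\lambda^2\chi^2\big(\tr(h_jh_k)+2\tr(h_2^2M_{jk})+O(\sigma^2\rho^2)\big).
\]
Thus $s_{11}=4n\lambda^2+O(\sigma\lambda^2)$ and $s_{11}-s_{12}=O(\sigma\lambda^2\rho)$. Using \eqref{alt} and $\tr((h_1-h_2)^2)=O(\varepsilon^2\rho^2)$, we also get
\[
s_{11}-2s_{12}+s_{22}=8n\sigma\lambda^2\rho^2+O((\varepsilon+\sigma^2)\lambda^2\rho^2).
\]
The three errors contribute $O((\sqrt\sigma+\varepsilon/\sigma)Q)$, which is negligible.

Altogether,
\begin{equation}\label{principal}
\mathcal L\ge8(E_1-nE_0)+8(K_1-2nK_0)-C\tau^{-1/2}\mathcal Q.
\end{equation}

\subsection{Two Gaussian inequalities}

We shall show that
\begin{equation}\label{two}
E_1\ge2(n-1)E_0-C\tau^{-1}\mathcal Q,\qquad K_1\ge(2n+2)K_0-C\tau^{-1}\mathcal Q.
\end{equation}
Since $n\ge3$, we have $2(n-1)>n$. So \eqref{principal} and \eqref{two} give $\mathcal L\gtrsim\mathcal Q$ once $\tau=\tau(n)$ is large. As $\mathcal Q\ge K_0\ge\sigma\tau\lambda\|F\|^2$, inequality \eqref{goal} then follows from \eqref{hodge}.

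To prove \eqref{two}, use the variables $(x,Z)$, where $Z=\chi(y)^{1/2}(x-y)$. For fixed $x$ we have $\p_yZ=-\chi^{1/2}I+O(\sigma\rho)$ on the convex set $\frac12\BB$, so this is a change of variables. Extend $F$ and $G$ by zero to $\R^{2n}$. By \eqref{weight},
\[
d\mu=(1+O(\tau^{-1}))\,d\mu_0,\qquad d\mu_0=e^{\lambda|Z|^2}dx\,dZ.
\]
Write $\|\cdot\|_0$ for the norm of $L^2(\mu_0)$, and $\p_x'$ for the $x$-gradient at fixed $Z$. Put
\[
k=\tau r^2+|Z|^2,\qquad\tilde G=\chi^{-1/2}G,\qquad\Xi=\p'_x\tilde G+\p_ZH.
\]
Then $\rho^2=(1+O(\sigma))k$ and $|V_2|=(1+O(\sigma))|\p_ZF|$. The chain rule gives
\[
\p_xG=\p_x'G+\chi^{1/2}\p_ZG,\qquad\p_yF=-\chi^{1/2}\p_ZF+O(\sigma\rho|V_2|).
\]
Since $V_1-V_2=h_1\p_xG+h_2\p_yF$, it follows from \eqref{close} that
\[
|V_1-V_2-\Xi|\lesssim\sigma\big(|V_1-V_2|+|G|+\rho|V_2|\big)\lesssim(\sigma Q/\lambda)^{1/2}.
\]
Up to errors $O(\tau^{-1}\mathcal Q)$, the quantities $E_1,E_0,K_1,K_0$ therefore equal, respectively,
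\begin{equation}\label{flat}
\lambda\|\Xi\|_0^2,\quad\lambda^2\|H\|_0^2,\quad\sigma\lambda\|k^{1/2}\p_ZF\|_0^2,\quad\sigma\lambda^2\|k^{1/2}F\|_0^2.
\end{equation}

Let $\phi(Z)$ have compact support, let $e$ be a unit vector, and let $\kappa(Z)$ be smooth. Integration by parts gives
\begin{equation}\label{gauss}
\begin{aligned}
\int\kappa|\p_e\phi|^2e^{\lambda|Z|^2}dZ={}&\int\kappa\,|\p_e(e^{\lambda|Z|^2}\phi)|^2e^{-\lambda|Z|^2}dZ\\
&+2\lambda\int\big(\kappa+(e\cdot Z)\p_e\kappa\big)|\phi|^2e^{\lambda|Z|^2}dZ.
\end{aligned}
\end{equation}
Let $\Pi$ be the orthogonal projection in $L^2(e^{\lambda|Z|^2}dZ)$ onto the multiples of $e^{-\lambda|Z|^2}$. It annihilates $Z$-derivatives of compactly supported functions.

Take the Fourier transform in $x$, so that $\widehat\Xi=i\xi\widehat{\tilde G}+\p_Z\widehat H$. Each of the $n-1$ components orthogonal to $\xi$ has the form $\p_e\widehat H$, and we apply \eqref{gauss} to it with $\kappa=1$. To the component along $\xi$ we apply $\Pi$. Plancherel's theorem gives
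\begin{equation}\label{first}
\|\Xi\|_0^2\ge2(n-1)\lambda\|H\|_0^2+\|\p_x'\Pi\tilde G\|_0^2.
\end{equation}
With \eqref{flat}, this proves the first inequality in \eqref{two}.

Next apply \eqref{gauss} to $F$ with $\kappa=k\ge\tau r^2$, and sum over an orthonormal basis. The Gaussian Poincar\'e inequality states that $\int|\nabla u|^2e^{-\lambda|Z|^2}\ge2\lambda\int u^2e^{-\lambda|Z|^2}$ when $u$ has Gaussian mean zero. Using it in the first term, we get
\begin{equation}\label{second}
\begin{aligned}
\|k^{1/2}\p_ZF\|_0^2&\ge2\tau\big(\|F\|_0^2-\|\Pi F\|_0^2\big)+\lambda\int(2nk+4|Z|^2)F^2d\mu_0\\
&\ge(2n+2)\lambda\|k^{1/2}F\|_0^2-2\tau\|\Pi F\|_0^2.
\end{aligned}
\end{equation}
Finally, $\Pi\tilde G$ is supported in $x\in\BB$, and $F=\tilde G-H+O(\sigma|G|)$. The Poincar\'e inequality in $\BB$ and \eqref{first} give
\[
\lambda\|\Pi F\|_0^2\lesssim\lambda\big(\|\Xi\|_0^2+\|H\|_0^2+\sigma^2\|G\|_0^2\big)\lesssim\mathcal Q.
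\]
Multiplying \eqref{second} by $\sigma\lambda$ and recalling that $\sigma\tau=\tau^{-1}$, we obtain the second inequality in \eqref{two}. Proposition \ref{carleman} is proved.

\section{Proof of Proposition \ref{linear}}\label{sec_linear}

The hypothesis \eqref{cauchy} and the conclusion are invariant under the normalizations in the definition of a nearly flat operator. We may therefore assume that $\Omega\subset\frac12\BB$ and that $P_0$ is defined on $\ol\BB$ as in that definition. Extend $P_1-P_0$ to $\ol\BB$ by a continuous linear extension operator \cite{Se64}, so that $P_1$ is close to $P_0$ on $\ol\BB$. Below, limits are taken in $C^\infty$ as $P_1,P_2\to P_0$, and constants depend only on $P_0$ and $\Omega$.

Choose a spanning family $\mathbf v_0:\ol\BB\to\R^m$ for $P_0$. Let $\mathbf v$ solve $P_1\mathbf v=0$ in $\BB$ with the same boundary values. Then $\mathbf v\to\mathbf v_0$ on $\ol\BB$, so $\mathbf v$ is spanning, and $T\mathbf v\to\mathbf v_0$ on $\ol\Omega$.

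\subsection{Choice of the gauge}

For $y\in\ol\Omega$, determine $(c,x)=(c(y),\Phi(y))$ near $(1,y)$ by the $n+1$ conditions
\[
T\mathbf v(y)-c\,\mathbf v(x)\ \perp\ \mathbf v(x),\p_1\mathbf v(x),\dots,\p_n\mathbf v(x).
\]
When $P_1=P_2=P_0$, the Jacobian of this system at $(1,y)$ is minus the Gram matrix of $n+1$ independent vectors. The implicit function theorem gives a smooth solution with $(c,\Phi)\to(1,\Id)$. On $\p\Omega$ we have $T\mathbf v=\mathbf v$, so $c=1$ and $\Phi=\Id$ there. Extended by the identity, $\Phi$ is a small Lipschitz perturbation of the identity of $\R^n$. Hence it is a diffeomorphism of $\ol\Omega$.

Replace $P_2$ by the operator $w\mapsto\kappa\,(P_2(c\,w\circ\Phi))\circ\Phi^{-1}$. Here the function $\kappa>0$ is chosen so that the matrices of principal coefficients of this operator and of $P_1$ have equal traces. Then $Tv$ is replaced by $(Tv/c)\circ\Phi^{-1}$. We still have $P_2\to P_0$, and \eqref{cauchy} holds with new coefficients. In addition, $N=T\mathbf v-\mathbf v$ now satisfies
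\begin{equation}\label{orth}
N(y)\perp\mathbf v(y),\p_1\mathbf v(y),\dots,\p_n\mathbf v(y),\qquad y\in\ol\Omega.
\end{equation}
It remains to show that $P_2=P_1$. Put $d=\|N\|_{C^4(\ol\Omega)}$, so that $d\to0$.

We have $(P_2-P_1)\mathbf v=-P_2N$. A second order operator that annihilates $\mathbf v$ at a point is a multiple of $P_1$ there, and so it vanishes there if its principal part is trace free. Thus the coefficients of $P_2-P_1$ are recovered from $P_2N$ by a pointwise linear map, which is uniformly bounded in $C^2$. In the same way the $e_\alpha$ are recovered from $\sum e_\alpha\p^\alpha\mathbf v=\p_\nu N$. Hence
\begin{equation}\label{small}
\|P_2-P_1\|_{C^2(\ol\Omega)}+\sum_{|\alpha|\le1}\|e_\alpha\|_{C^2(\p\Omega)}\le Cd.
\end{equation}

\subsection{A superlinear estimate}

Suppose that $d>0$, and let $r=C_1d$. By \eqref{small}, the conditions \eqref{hyp} hold if $C_1$ is a large fixed constant and $P_1,P_2$ are close enough to $P_0$.

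Choose $S=\sum_{|\alpha|\le1}s_\alpha\p^\alpha$ with $s_\alpha=0$ and $\p_\nu s_\alpha=e_\alpha$ on $\p\Omega$, and with $\|s_\alpha\|_{C^2}\le Cd$. Define
\[
W(y)v=(Tv-v-Sv)(y),\qquad v\in\HH.
\]
By elliptic regularity $W\in C^\infty(\ol\Omega;\HH^*)$, and by \eqref{cauchy} we have $W=\p_\nu W=0$ on $\p\Omega$. Moreover,
\[
(P_2W)v=-(P_2-P_1)(v+Sv)-[P_1,S]v.
\]
The weight $\psi$ is bounded for $|x-y|\le r$. Interior estimates on this ball give
\[
|\p^\alpha v(y)|\le Cr^{-|\alpha|-n/2}\|v\|_y,\qquad|\alpha|\le3.
\]
Therefore
\[
\|P_2W(y)\|_y\le C(dr^{-2}+d^2r^{-3})r^{-n/2}\le Cr^{-1-n/2},
\]
and Proposition \ref{carleman} yields
\begin{equation}\label{Wbound}
\int_\Omega\|W(y)\|_y^2\,dy\le Cr^{-n}.
\end{equation}

Fix $y$, and test $W(y)$ on $v(x)=N(y)\cdot\mathbf v(x)$. By \eqref{orth}, $v$ and $\nabla v$ vanish at $y$. Thus $W(y)v=|N(y)|^2$ and $|v(x)|\le C|N(y)||x-y|^2$. Since $\psi\ge|x-y|^2/r^2$, we get $\|v\|_y\le Cr^{2+n/2}|N(y)|$. Hence $|N(y)|\le Cr^{2+n/2}\|W(y)\|_y$, and \eqref{Wbound} gives
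\[
\|N\|_{L^2(\Omega)}\le Cr^2\le Cd^2.
\]

Let $l>4+n/2$ be an integer. Since $N$ is bounded in $H^{4l}(\Omega)$, Sobolev embedding and interpolation give
\[
d\le C\|N\|_{H^l}\le C\|N\|_{L^2}^{3/4}\|N\|_{H^{4l}}^{1/4}\le Cd^{3/2}.
\]
This is impossible for small $d>0$. So $d=0$, and $P_2=P_1$ by \eqref{small}. Undoing the change of gauge, we obtain $Tv=c\,(v\circ\Phi)$. This proves Proposition \ref{linear}, and with it Theorem \ref{main}.

\section{Proof of Theorem \ref{global}}\label{sec_global}

We use the following case of \cite[Theorem 1]{Li88}. If $A$ satisfies (G1), and $u$ solves \eqref{bvp} with $\|u\|_{L^\infty}+\|f\|_{C^2}\le C_1$, then $\|u\|_{C^{1,\beta}(\ol\Omega)}\le C$. Here $\beta\in(0,1)$ and $C$ depend only on $\Omega$, $C_0$ and $C_1$. Note that $\|u\|_{L^\infty}\le\|f\|_{L^\infty}$ by the maximum principle.

Let $\gamma$ satisfy (H1) and (G1), and let $f\in C^\infty(\p\Omega)$. The set of $t\in[0,1]$ for which \eqref{bvp} has a smooth solution with data $tf$ contains $0$. It is open by Appendix \ref{app_B}, and closed by the bound above and Schauder estimates. So \eqref{bvp} is solvable. The difference $w$ of two solutions satisfies an elliptic equation of the form $\nabla\cdot(a\nabla w+bw)=0$, so the solution is unique, again by Appendix \ref{app_B}. Thus (H2) holds with $\U=C^\infty(\p\Omega)$.

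By Theorem \ref{main}, it remains to show that $\mathcal R_\gamma=\ol\Omega\times\R\times\R^n$ when (G2) also holds. For $R\ge1$, the function $u_{Rf}/R$ solves the problem with data $f$ and flux
\[
A^R(x,s,p)=R^{-1}A(x,Rs,Rp)=\gamma(x,Rs,Rp)p.
\]
This flux satisfies (G1) with the same constant. Taking $\xi\perp p$ in (G1) gives $C_0^{-1}\le\gamma\le C_0$. Hence (G2) implies that $A^R\to\gamma_\infty(x)p$ as $R\to\infty$, uniformly for bounded $p$.

Let $v_f$ solve $\nabla\cdot(\gamma_\infty\nabla v_f)=0$ with data $f$. The uniform $C^{1,\beta}$ bound and uniqueness for this linear problem give $u_{Rf}/R\to v_f$ in $C^1(\ol\Omega)$, uniformly for $f$ in compact subsets of $C^\infty(\p\Omega)$.

Fix $(x,s,p)$. By Lemma \ref{jets} there is a space $E\subset C^\infty(\p\Omega)$ of dimension $n+1$ on which $f\mapsto(v_f(x),\nabla v_f(x))$ is an isomorphism onto $\R^{n+1}$. On the closed unit ball of $E$, the continuous maps
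\[
f\mapsto R^{-1}\big(u_{Rf}(x)-s,\ \nabla u_{Rf}(x)-p\big)
\]
converge uniformly to this isomorphism. By Brouwer's theorem they have a zero for large $R$. Thus $(x,s,p)\in\mathcal R_\gamma$, and Theorem \ref{global} is proved.

\appendix

\section{Proof of Lemma \ref{jets}}\label{app_A}

This duality argument goes back to Malgrange \cite{Ma56}; see also \cite{LLS20,OA1}. Extend $P$ to a slightly larger smooth domain $\tilde\Omega\supset\ol\Omega$ on which it is still invertible. Let $\ell$ be a distribution supported in a finite set $Y\subset\ol\Omega$ that annihilates all solutions smooth on the closure of $\tilde\Omega$.

Solve $P^tw=\ell$, $w|_{\p\tilde\Omega}=0$. The distribution $w$ is smooth away from $Y$, and Green's formula shows that its conormal derivative vanishes on $\p\tilde\Omega$. By unique continuation in the connected set $\tilde\Omega\setminus Y$, it is supported in $Y$. If $w$ has order $k\ge0$ at a point of its support, then by ellipticity $P^tw$ has order exactly $k+2$ there.

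If $Y=\{y\}$ and $\ell$ has order at most two, then $w$ is a multiple of $\delta_y$, so $\ell$ is a multiple of $v\mapsto Pv(y)$. This gives (i). If $\ell$ has order at most one, then $w=0$ and $\ell=0$. This gives (ii).

\section{The Dirichlet problem near an elliptic solution}\label{app_B}

Let $u$ be an elliptic solution of \eqref{bvp}. Taking $\xi\perp\nabla u$ in the ellipticity condition gives $\gamma(Ju)>0$. So $u$ obeys the maximum principle, and in particular $u_{s_0}=s_0$.

Consider an elliptic operator $Lv=\nabla\cdot(a\nabla v+bv)$ with smooth coefficients. Its transpose $L^tw=\nabla\cdot(a^T\nabla w)-b\cdot\nabla w$ has no term of order zero. By the maximum principle and the Fredholm alternative, both $L^t$ and $L$ are invertible on every smooth subdomain. This applies to \eqref{lin}.

Fix $0<\alpha<1$. For each $k\ge0$, the map
\[
u\mapsto\big(\nabla\cdot A(Ju),u|_{\p\Omega}\big)
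\]
is smooth from $C^{k+2,\alpha}(\ol\Omega)$ to $C^{k,\alpha}(\ol\Omega)\times C^{k+2,\alpha}(\p\Omega)$, and its differential at an elliptic solution is an isomorphism. By the inverse function theorem, nearby data have a unique nearby solution, which is elliptic and depends smoothly on the data. By Schauder theory this solution is smooth when the data are. Applying this for every $k$, at every such solution, gives the smooth dependence used in Section \ref{sec_main}.

If $\gamma(\cdot,s_0,0)>0$, the constant $s_0$ is an elliptic solution, and so (H2) holds near $s_0$. Finally, two maps as in (H2) agree on a subset of $\U$ that is closed, is open by local uniqueness, and contains $s_0$. They therefore agree on $\U$.

\end{document}
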